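\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\var}{\varepsilon}
\newcommand{\pa}{\partial}

\begin{document}

\title[Cercignani's conjecture and long-range interactions]
{The range of validity of Cercignani's conjecture for the Boltzmann
equation with short-range and long-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cercignani's conjecture asks whether Boltzmann's entropy production $D$ controls
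the relative entropy $H$ linearly. For a collision kernel with kinetic exponent
$\gamma$ and angular singularity of order $\nu$, and for densities with bounded
entropy and a bounded exponential moment of order $\beta\in[0,2]$, we prove that
it holds if and only if $2\gamma\ge(2-\beta)(2-\nu_+)$. The case $\beta=0$, where
only mass, energy and entropy are controlled, proves a conjecture of Desvillettes,
Mouhot and Villani. For hard spheres the condition is $\beta\ge1$, which is the decay
created by the equation, so that Cercignani's inequality holds at positive times
along every conservative solution of finite entropy. When the linear inequality
fails, we find the optimal substitute, logarithmic factors included, for hard spheres
and for all long-range inverse power laws. No smoothness and no pointwise lower
bound are assumed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

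\subsection{The Boltzmann equation and its entropy production}

The velocity distribution $f(t,v)\ge0$, $v\in\R^N$, $N\ge2$, of a spatially
homogeneous rarefied gas evolves according to
\begin{equation}\label{BE}
\frac{\pa f}{\pa t}=Q(f,f)=\int_{\R^N\times\Sp}B(|v-v_*|,\cos\theta)\,
(f'f'_*-ff_*)\,dv_*\,d\sigma .
\end{equation}
Here $f,f_*,f',f'_*$ are the values of $f$ at $v$, $v_*$,
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\,\sigma,\qquad
v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\,\sigma,
\]
and $\theta\in[0,\pi]$ is the angle between $v-v_*$ and $\sigma$. Since mass, momentum
and energy are conserved, we normalize them by
\begin{equation}\label{norm}
\int f\,dv=1,\qquad\int f\,v\,dv=0,\qquad\int f\,|v|^2\,dv=N .
\end{equation}
The corresponding equilibrium is $M(v)=(2\pi)^{-N/2}e^{-|v|^2/2}$. The $H$ theorem
states that $\frac{d}{dt}H(f|M)=-D(f)$, where
\[
H(f|M)=\int f\log\frac fM\,dv,\qquad
D(f)=\frac14\int B\,\Psi(ff_*,f'f'_*)\,dv\,dv_*\,d\sigma,
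\]
and $\Psi(x,y)=(x-y)\log(x/y)\in[0,+\infty]$, with $\Psi(0,0)=0$.
Cercignani \cite{Ce} proposed in 1982 to quantify the $H$ theorem by the inequality
\begin{equation}\label{CC}
D(f)\ge\lambda\,H(f|M),
\end{equation}
with $\lambda>0$ depending only on suitable {\em a priori} bounds on $f$.

\subsection{Assumptions on the collision kernel}

Our kernels satisfy the two following conditions.
\begin{itemize}
\item[{\bf H1.}] $B=|v-v_*|^\gamma\,b(\cos\theta)$, with $\gamma>-N$.
\smallskip
\item[{\bf H2.}] The function $b$ is nonnegative, integrable on the sphere away
from $\theta=0$, and
\[
b(\cos\theta)\sim C_b\,\theta^{-(N-1)-\nu}\quad\mbox{as }\theta\to0,
\]
for some $C_b>0$ and $\nu<2$, $\nu\neq0$.
\end{itemize}
The borderline value $\nu=0$ and mollified kinetic parts are discussed in
Remark~\ref{rem:ext}. We set once and for all
\[
\alpha=\nu_+=\max\{\nu,0\}\in[0,2),\qquad\kappa=2-\gamma-\alpha .
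\]
Thus $\alpha=0$ is the case of angular cutoff. In dimension $3$, hard spheres correspond
to $\gamma=1$, $\alpha=0$, and the repulsive potential $|x|^{-s}$, $s>1$,
to $\gamma=1-4/s$, $\alpha=2/s$.

\subsection{Goals, existing results and difficulties}

Desvillettes and Mouhot \cite{DM} proved existence and uniqueness for \eqref{BE}
with long-range hard and moderately soft potentials. They named as the next objective
the large time behavior, to be obtained from new estimates of the entropy production,
and they drew attention to the threshold $\gamma+\nu=0$. The Cauchy theory has since
been much extended (see for instance \cite{FG,FM,ISV}). Our goal is to determine
exactly which entropy production estimates are true.

The first lower bounds on $D$ are due to Desvillettes \cite{D89}, who controlled
the distance of $\log f$ to the collision invariants when $f$ is bounded below, and to
Carlen and Carvalho \cite{CC}. Inequality \eqref{CC} is false for the physical kernels
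if only the entropy is controlled (see \cite{We,BC}). Bobylev and Cercignani \cite{BC}
showed that it remains false, for Maxwell molecules and hard spheres, under bounds on
polynomial moments and Sobolev norms together with a Gaussian lower bound. After the
work of Toscani and Villani \cite{TV}, Villani \cite{Vi} obtained two positive results.
First, \eqref{CC} holds if $B\ge c\,(1+|v-v_*|^2)$. Second, for the physical kernels,
$D\ge\lambda_\var H^{1+\var}$ for all $\var>0$, provided that $f$ has enough moments
and derivatives and satisfies a pointwise lower bound. Exponential relaxation for hard
spheres is known, but its quantitative proof \cite{Mo} has to pass to the linearized
equation near equilibrium.

As far as we know, three questions were left open.
\begin{enumerate}
\item What is the effect of long-range interactions? Desvillettes, Mouhot and Villani
\cite{DMV} conjectured that \eqref{CC} holds if and only if $\gamma+\nu_+\ge2$.
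\item Can a stronger decay of $f$ restore \eqref{CC} for physical kernels, and if so,
which decay is needed?
\item When \eqref{CC} fails, what is the best inequality, and does it really
require smoothness and lower bounds?
\end{enumerate}
We answer all three. The main difficulty is that the equilibrium $M$ is not the
Maxwellian which $D$ detects: a very small mass at high speed can carry a visible part
of the energy while producing little entropy. A second difficulty is that the
estimates which exploit grazing collisions, such as those of \cite{ADVW}, contain a
remainder which does not vanish at equilibrium.

We therefore compare $\sqrt f$ with the square root of a Maxwellian $\MM$ fitted
to the bulk of $f$, and we come back to $M$ only at the end. To find $\MM$ we use the
infinitesimal rotations of $v-v_*$. This idea goes back to Boltzmann, and it was made
quantitative by Desvillettes and Villani \cite{DV} and Desvillettes \cite{D15} for the
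Landau equation (see also \cite{BD}). Here it is applied in weak form to
$\sqrt{ff_*}$, which requires no regularity. Large velocities are then controlled by
selecting collisions according to their momentum transfer. The gain of the weight
$|v|^\nu$ which results is a nonlinear counterpart of the one found for the
linearized operator by Mouhot and Strain \cite{MS}, and in sharp form in
\cite{GS,AMUXY}. A further logarithmic gain is what makes \eqref{CC} true under
exponential decay. Our counterexamples follow the idea of \cite{BC}.

\subsection{Notation}

We write $\jb v=(1+|v|^2)^{1/2}$ and $\log_+=\max\{\log,0\}$. A {\em Maxwellian} is a
function $\MM=\exp(q_0+q_1\cdot v-q_2|v|^2)$ with $q_2>0$. It satisfies
$\MM'\MM'_*=\MM\MM_*$. For a collision we put
\[
r=|v-v_*|,\qquad\delta=|v'-v|=|v'_*-v_*|=r\sin(\theta/2).
\]
Integrals are taken over all the variables unless a domain is indicated.

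We fix $H_0>0$, and call $\CC$ the set of the functions $f\ge0$ which satisfy
\eqref{norm} and $H(f|M)\le H_0$. Given a weight $m$ and a finite number $A>\int Mm$,
we set
\[
\CC_m=\Big\{f\in\CC\ ;\ \int f\,m\,dv\le A\Big\}.
\]
The weights will be $m=\jb v^k$ with $k>2$, and $m=e^{a|v|^\beta}$ with $a>0$,
$\beta\in[0,2]$. For $\beta=2$, the condition on $A$ forces $a<1/2$.
For $\beta=0$, we have $\CC_m=\CC$.

The letters $c,C$ stand for positive constants which depend only on $N,B,H_0$, and on
$m,A$ when these are present. We write $X\asymp Y$ for $cY\le X\le CY$.

\subsection{Statement of the results}

We begin with the key estimate. It is linear in $D$, holds for all our kernels, and
uses no moment beyond the energy.

\begin{theorem}\label{th:key}
Assume {\bf H1-H2}. There are $D_0\in(0,1/e)$ and $C>0$ such that, for any $f\in\CC$
with $0<D(f)\le D_0$, one can find a Maxwellian $\MM$ satisfying
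\begin{equation}\label{Mbounds}
C^{-1}e^{-C|v|^2}\le\MM(v)\le C\,e^{-|v|^2/C}
\end{equation}
and
\begin{equation}\label{key}
\int\big(\sqrt f-\sqrt{\MM}\big)^2\,\jb v^{\gamma+\alpha}\,
(1+L)^{1-\alpha/2}\,dv\le C\,D(f),
\end{equation}
where
\[
L(v)=\min\Big\{\log_+\frac{f(v)}{\MM(v)},\ \jb v^2,\ \log\frac1{D(f)}\Big\}.
\]
\end{theorem}

Our main result gives the range of validity of Cercignani's conjecture.

\begin{theorem}\label{th:main}
Assume {\bf H1-H2}, and let $m=e^{a|v|^\beta}$ with $\beta\in[0,2]$. There exists
$\lambda>0$ such that $D(f)\ge\lambda\,H(f|M)$ for all $f\in\CC_m$ if and only if
\begin{equation}\label{crit}
2\gamma\ge(2-\beta)(2-\nu_+).
\end{equation}
In particular, \eqref{CC} holds on the whole of $\CC$ if and only if
$\gamma+\nu_+\ge2$.
\end{theorem}

Next we identify the best inequality when $\gamma+\nu_+<2$. It is described by
\[
\Theta(\eta)=\inf\big\{D(f)\ ;\ f\in\CC_m,\ H(f|M)\ge\eta\big\}.
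\]

\begin{theorem}\label{th:mod}
Assume {\bf H1-H2} with $\kappa>0$, and either $\nu>0$ or $\gamma\ge0$. Then, for
$\eta>0$ small enough:
\begin{itemize}
\item[(i)] if $\CC_m=\CC$, then $\Theta(\eta)=0$;
\item[(ii)] if $m=\jb v^k$ with $k>2$, then
\[
\Theta(\eta)\asymp\eta^{1+\frac{\kappa}{k-2}}\,|\log\eta|^{1-\alpha/2};
\]
\item[(iii)] if $m=e^{a|v|^\beta}$ with $\beta\in(0,2]$, then
\[
\Theta(\eta)\asymp\frac{\eta}{|\log\eta|^{p_+}},\qquad
p=\frac\kappa\beta-1+\frac\alpha2=\frac{(2-\beta)(2-\alpha)-2\gamma}{2\beta}.
\]
\end{itemize}
\end{theorem}

The threshold $\gamma+\nu=0$, which governs the spectral gap of the linearized
operator, has the following nonlinear meaning.

\begin{proposition}\label{pr:hell}
Assume {\bf H1-H2}. The inequality
\[
D(f)\ge\lambda\,\inf_{\MM\ {\rm Maxwellian}}\big\|\sqrt f-\sqrt{\MM}\big\|_{L^2}^2
\]
holds on $\CC$ with some $\lambda>0$ if and only if $\gamma+\nu_+\ge0$.
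\end{proposition}

Finally we apply Theorem~\ref{th:main} to equation \eqref{BE}. We consider weak
solutions which satisfy \eqref{norm} at all times, and the $H$ theorem in the form
\begin{equation}\label{Hth}
H(f(t_2)|M)+\int_{t_1}^{t_2}D(f(t))\,dt\le H(f(t_1)|M)\le H_0,\qquad0\le t_1\le t_2 .
\end{equation}
For hard spheres, every conservative solution of finite entropy satisfies the
$H$ theorem, with equality \cite{Lu}.

\begin{corollary}\label{cor}
Let $N=3$ and let $f$ be such a solution. Then
\[
D(f(t))\ge\lambda\,H(f(t)|M),\qquad
H(f(t)|M)\le e^{-\lambda(t-t_0)}\,H(f(t_0)|M)\qquad(t\ge t_0)
\]
in each of the following cases.
\begin{itemize}
\item[(i)] $B$ is the hard spheres kernel and $t_0>0$ is arbitrary. Then $\lambda>0$
depends only on $B$, $t_0$ and $H_0$.
\item[(ii)] $B$ satisfies {\bf H1-H2} with $\gamma\in(0,1]$, $\nu\in(0,2)$ and
$b(\cos\theta)\sin\theta\asymp\theta^{-1-\nu}$ on $(0,\pi)$, $t_0=0$, and
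$f(0)\in\CC_m$ with $m=e^{a|v|^\beta}$ for some $\beta\in(0,2]$ satisfying \eqref{crit}.
Then $\lambda>0$ depends only on $B,H_0,m,A$.
\end{itemize}
\end{corollary}

\begin{remark}
In dimension $3$, condition \eqref{crit} reads $\beta\ge1$ for hard spheres, and
\[
\beta\ge\frac{s+2}{s-1}
\]
for the potential $|x|^{-s}$. So for Maxwell molecules ($s=4$), any Gaussian
moment suffices, however small $a$ is, and for soft potentials ($s<4$) none of our
classes does. Proposition~\ref{pr:hell} gives a linear inequality exactly when $s\ge2$.
The kernels of the hard potentials $s>4$ can be put in the form required in
Corollary~\ref{cor}~(ii), because $Q(f,f)$ and $D(f)$ depend on $b$ only through
$b(\cos\theta)+b(-\cos\theta)$.
\end{remark}

\begin{remark}\label{rem:ext}
The proofs of the lower bounds on $D$ use $B$ only for $r$ bounded away from $0$.
They therefore apply to the mollified kernels of \cite{DM}. They also apply when $\nu=0$,
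with $\alpha=0$. Since $D$ is monotone in $B$, comparison with a small positive $\nu$
shows that the last assertion of Theorem~\ref{th:main} holds for $\nu=0$ too. We do not
treat the Landau operator, which formally corresponds to $\nu=2$.
\end{remark}

\subsection{Plan of the paper}

Theorem~\ref{th:key} is proven in Section~\ref{sec:key}. In Section~\ref{sec:low} we
deduce from it all the lower bounds on $D$ stated above, and Corollary~\ref{cor}.
Section~\ref{sec:opt} contains the examples which show that these bounds are optimal.

\section{Proof of the key estimate}\label{sec:key}

In this section $f\in\CC$ and $D=D(f)<+\infty$. We put $g=\sqrt f$ and $G=gg_*$.
Since $\Psi(x,y)\ge4(\sqrt x-\sqrt y)^2$,
\begin{equation}\label{hell}
\int B\,(G'-G)^2\le D .
\end{equation}
By {\bf H2}, we can fix $s_0\in(0,1/10]$ such that
\begin{equation}\label{ang}
b(\cos\theta)\asymp\theta^{-(N-1)-\nu}\qquad\mbox{when }\sin(\theta/2)\le s_0 .
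\end{equation}

Let $R_0=2\sqrt N$. There are $c_0>0$, depending only on $N$ and $H_0$, and a set
$E_f\subset\{|v|\le R_0\}$ such that
\begin{equation}\label{core}
\int_{|v|\le R_0}f\ge\frac34,\qquad|E_f|\ge c_0,\qquad f\ge c_0\ \mbox{ on }E_f .
\end{equation}
Indeed, the first bound is Chebyshev's inequality. Let $E_f$ be the subset of the ball
$\{|v|\le R_0\}$ where $f\ge(4|\{|v|\le R_0\}|)^{-1}$, so that $\int_{E_f}f\ge1/2$. We have
$\int f\log_+f\le\int f\log_+(f/M)\le H_0+1$. Hence $1/2\le K|E_f|+(H_0+1)/\log K$ for
all $K>1$, and we take $\log K=4(H_0+1)$.

\subsection{Bounded velocities}

We first construct the Maxwellian.

\begin{proposition}\label{pr:loc}
If $D\le D_0$ with $D_0$ small enough, there is a Maxwellian $\MM=\mu^2$ satisfying
\eqref{Mbounds} and
\begin{equation}\label{loc}
\int(g-\mu)^2\,e^{-|v|^2}\,dv\le C\,D .
\end{equation}
\end{proposition}

\begin{proof}
{\em Step 1: averaging on collision spheres.} For a function $F(v,v_*)$, let
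$\Pi F(v,v_*)$ be the mean of $F(v',v'_*)$ over $\sigma\in\Sp$. In the variables
$v+v_*$ and $z=v-v_*$, this is the mean over the direction of $z$. So $\Pi$ is an orthogonal
projection in $L^2(\R^{2N})$, which commutes with the multiplication by functions
of $r$ and of $|v|^2+|v_*|^2$.

Let $b_0(\cos\theta)$ be the indicator of $s_0/2\le\sin(\theta/2)\le s_0$. The form
\[
\iint b_0(\omega\cdot\sigma)\,(\phi(\sigma)-\phi(\omega))^2\,d\sigma\,d\omega
\]
on $L^2(\Sp)$ is diagonalized by the spherical harmonics. Its eigenvalues are
$2\int b_0\,(1-P_l(\cos\theta))\,d\sigma$, where $P_l$ is the zonal polynomial of degree
$l$ with $P_l(1)=1$. They are positive for $l\ge1$ and tend to $2\int b_0\,d\sigma$. Hence the
form has a spectral gap. Since $b\ge c\,b_0$, \eqref{hell} gives
\begin{equation}\label{gap}
\int r^\gamma\,(G-\Pi G)^2\,dv\,dv_*\le C\,D .
\end{equation}
We introduce $\chi(v)=e^{-|v|^2/2}$, $u=g\chi$, $W=(1+|v|^2+|v_*|^2)^{2N+2}$, and
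\[
Y=(1-\Pi)(uu_*)=\chi\chi_*\,(G-\Pi G),\qquad\EE^2=\int Y^2\,r^2\,W\,dv\,dv_*<+\infty .
\]

\smallskip\noindent
{\em Step 2: a first order system for $u$.} Let $\rho=\int u$, and let $\bar v$ be the mean
of the probability density $u/\rho$. We have $\|u\|_{L^2}\le1$, each moment of $u$ is bounded
by the Cauchy--Schwarz inequality, and $u\ge c$ on $E_f$. By \eqref{core}, a fixed
proportion of $E_f$ lies outside any sufficiently thin slab. It follows that
$\rho\asymp1$, that $|\bar v|\le C$, and that the eigenvalues $T_1,\dots,T_N$ of the
covariance matrix of $u/\rho$ satisfy $T_i\asymp1$. We use the variables $y=v-\bar v$,
$y_*=v_*-\bar v$, in an orthonormal basis where this matrix is diagonal.

For $i\ne j$, the vector field
\[
X_{ij}=(y-y_*)_i\,(\pa_{y_j}-\pa_{y_{*j}})-(y-y_*)_j\,(\pa_{y_i}-\pa_{y_{*i}})
\]
generates rotations of $z$ at fixed $v+v_*$. Thus $\Pi X_{ij}=0$, and
\begin{equation}\label{weak}
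\int uu_*\,X_{ij}\Phi=\int Y\,X_{ij}\Phi
\end{equation}
for all smooth $\Phi$ whose gradient grows at most polynomially. We take
$\Phi=\varphi(y)\,y_{*i}$, so that
\[
X_{ij}\Phi=\big[(y-y_*)_i\,\pa_j\varphi-(y-y_*)_j\,\pa_i\varphi\big]\,y_{*i}
+(y-y_*)_j\,\varphi .
\]
The integral of this expression against $u_*\,dy_*$ is
$\rho\,(y_j\varphi-T_i\,\pa_j\varphi)$. Moreover
$|X_{ij}\Phi|\le C\,r\,\jb{v_*}(|\varphi|+|\nabla\varphi|)$. So \eqref{weak} yields
\begin{equation}\label{syst}
\Big|\int u\,(y_j\varphi-T_i\,\pa_j\varphi)\,dy\Big|
\le C\,\EE\,\Big(\int\frac{\jb{v_*}^2\,(|\varphi|+|\nabla\varphi|)^2}{W}\,dv\,dv_*\Big)^{1/2}.
\end{equation}
The last integral is bounded for $\varphi=y_j$, whence $|T_i-T_j|\le C\EE$. For a Schwartz
function $\varphi$, it is at most $C\|\varphi\|_{H^1}^2$. Put $T=T_1$. Given $j$, we apply
\eqref{syst} with any $i\neq j$ and replace $T_i$ by $T$, which costs
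$C\EE\|u\|_{L^2}\|\nabla\varphi\|_{L^2}$. We obtain
\begin{equation}\label{annih}
\Big|\int u\,a_j^*\varphi\,dy\Big|\le C\,\EE\,\|\varphi\|_{H^1},\qquad
a_j^*=y_j-T\pa_j,\qquad1\le j\le N .
\end{equation}

\smallskip\noindent
{\em Step 3: solution of the system.} Let $a_j=y_j+T\pa_j$. The harmonic oscillator
$\mathcal H=\sum_ja_j^*a_j$ has eigenvalues $0,2T,4T,\dots$, and its kernel is spanned by
$e^{-|y|^2/(2T)}$. We decompose $u=\Gamma+u^\perp$, where $\Gamma=c_1e^{-|y|^2/(2T)}$ is the
orthogonal projection of $u$ on this kernel. By \eqref{core}, $c_1\asymp1$.

Let $\psi$ be a finite linear combination of eigenfunctions with nonzero eigenvalues, and
$\varphi_j=a_j\mathcal H^{-1}\psi$. Then $\psi=\sum_ja_j^*\varphi_j$. Since
$\pa_l=(a_l-a_l^*)/(2T)$, and a product of at most two of the operators $a_l,a_l^*$ is
bounded relative to $1+\mathcal H$, we have $\|\varphi_j\|_{H^1}\le C\|\psi\|_{L^2}$.
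Thus \eqref{annih} gives $|\int u\psi|\le C\EE\|\psi\|_{L^2}$, and by density
\begin{equation}\label{uperp}
\|u^\perp\|_{L^2}\le C\,\EE .
\end{equation}

\smallskip\noindent
{\em Step 4: bound on $\EE$.} Let $\var\in(0,1)$. For $r\ge\var$ we have
$r^2W\chi^2\chi_*^2\le C_\var\,r^\gamma$, so this region contributes at most $C_\var D$ to
$\EE^2$, by \eqref{gap}. For $r<\var$ we use $\Pi(\Gamma\Gamma_*)=\Gamma\Gamma_*$, that is,
\[
Y=(1-\Pi)\big(u^\perp u_*+\Gamma\,u^\perp_*\big).
\]
Since $1-\Pi$ is a contraction which commutes with $r^2W\,{\bf1}_{r<\var}$, and
$W\le C\jb{v_*}^{4N+4}$ for $r<1$,
\[
\int_{r<\var}Y^2r^2W\le2\var^2\int_{r<1}(u^\perp)^2\,(u_*^2+\Gamma_*^2)\,W
\le C\,\var^2\,\|u^\perp\|_{L^2}^2 .
\]
We insert these two bounds in \eqref{uperp} and fix $\var$ small. This gives
$\|u^\perp\|_{L^2}^2\le CD$, which is \eqref{loc} for
\[
\mu=\Gamma/\chi=\exp(q_0+q_1\cdot v-q_2|v|^2),\qquad|q_0|+|q_1|+|q_2|\le C .
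\]

It remains to bound $q_2$ from below. Fix $R$, depending only on $N$ and $H_0$, such that
$e^{2q_0}|\{|v|\le R\}|\ge8$. If $D_0$ is small, \eqref{loc} implies
$\|\mu\|_{L^2(|v|\le R)}\le2$. By the symmetry $v\mapsto-v$,
\[
4\ge\int_{|v|\le R}e^{2q_0-2q_2|v|^2}\cosh(2q_1\cdot v)\,dv\ge8\,e^{-2(q_2)_+R^2}.
\]
Hence $q_2\ge\log2/(2R^2)$, and \eqref{Mbounds} follows.
\end{proof}

For the rest of the section we assume $0<D\le D_0<1/e$, and we write
\[
h=g-\mu,\qquad w(v)=\jb v^{\gamma+\alpha},\qquad\|h\|_w^2=\int h^2w\,dv,
\qquad\Lambda=\log(1/D).
\]

\subsection{Large velocities}

We shall use the collisions in which a fast particle expels a slow one from the bulk
of the gas. For $\varrho\ge2R_0$ we define
\[
B_\varrho=B\;{\bf1}_{r\ge2\varrho/s_0}\times
\begin{cases}
{\bf1}_{\varrho\le\delta\le2\varrho}&\mbox{if }\alpha>0,\\
{\bf1}_{s_0r/2\le\delta\le s_0r}&\mbox{if }\alpha=0.
\end{cases}
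\]
This kernel depends only on $r$ and $\theta$. In both cases $\varrho\le\delta\le s_0r$ on
its support, and by \eqref{ang}
\begin{equation}\label{rate}
\int_{\Sp}B_\varrho\,d\sigma\asymp\varrho^{-\alpha}\,r^{\gamma+\alpha}\,
{\bf1}_{r\ge2\varrho/s_0},
\end{equation}
uniformly in $\varrho$. If $B_\varrho\ne0$ and $|v_*|\le R_0$, then $r\ge40R_0$ and
\begin{equation}\label{geom}
r/2\le|v|,|v'|\le2r,\qquad\varrho/2\le|v'_*|\le|v'| .
\end{equation}
The next lemma says that the reverse collisions are rare.

\begin{lemma}\label{lem:gain}
Let $\tau(\varrho)=\int_{|v|\ge\varrho/2}f\,dv$. With constants independent of $\varrho$,
\[
\int_{|v_*|\le R_0}B_\varrho\,\big[(h')^2f'_*+\MM'\,(h'_*)^2\big]
\le C\,\varrho^{-\alpha}\,\big(\tau(\varrho)+e^{-c\varrho^2}\big)\,\|h\|_w^2 .
\]
\end{lemma}

\begin{proof}
The change of variables $(v,v_*,\sigma)\mapsto(v',v'_*,(v-v_*)/r)$ preserves the measure,
$r$ and $\theta$. By \eqref{geom} and \eqref{rate}, the left-hand side is therefore at most
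\[
C\,\varrho^{-\alpha}\int_{\varrho/2\le|v_*|\le|v|}w(v)\,
\big[h^2f_*+\MM\,h_*^2\big]\,dv\,dv_* .
\]
The first term in the integral contributes at most $\tau(\varrho)\|h\|_w^2$. For the second
one, \eqref{Mbounds} gives, when $|v_*|\ge\varrho/2$,
\[
\int_{|v|\ge|v_*|}w\,\MM\,dv\le C\,e^{-c\varrho^2}\,w(v_*).\qedhere
\]
\end{proof}

\begin{proposition}\label{pr:tail}
We have $\|h\|_w^2\le C\,D$.
\end{proposition}

\begin{proof}
Suppose first that $\|h\|_w$ is finite. From $G=\mu\mu_*+h\,g_*+\mu\,h_*$ and
$\mu'\mu'_*=\mu\mu_*$, we get
\[
h\,g_*=(G-G')-\mu\,h_*+h'g'_*+\mu'h'_* .
\]
We square this identity and integrate it against $B_\varrho\,{\bf1}_{|v_*|\le R_0}$.
By \eqref{core}, \eqref{rate} and \eqref{geom}, the left-hand side gives at least
$c\,\varrho^{-\alpha}\int_{|v|\ge3\varrho/s_0}h^2w$. On the right, the first term gives at
most $CD$ by \eqref{hell}. The second one gives at most
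$C\int\MM w\,\int_{|v_*|\le R_0}h_*^2\le CD$, by \eqref{loc}. The last two are handled by
Lemma~\ref{lem:gain}, with $\tau(\varrho)\le4N\varrho^{-2}$. Hence
\[
\int_{|v|\ge3\varrho/s_0}h^2w\le C\,\varrho^\alpha D+C\,\varrho^{-2}\,\|h\|_w^2 .
\]
The integral over $|v|\le3\varrho/s_0$ is at most $C_\varrho D$ by \eqref{loc}. We conclude by
fixing $\varrho$ large.

If $\gamma+\alpha\le0$, the norm $\|h\|_w$ is indeed finite. Otherwise, for $n\ge1$, we multiply
$B_\varrho$ by $\min\{1,n/r\}^{\gamma+\alpha}$ and replace $w$ by the bounded weight
$\min\{\jb v,n\}^{\gamma+\alpha}$, which lies between $1$ and $w$. Lemma~\ref{lem:gain} and
the argument above hold with constants independent of $n$, and we let $n\to\infty$.
\end{proof}

\subsection{The logarithmic gain}

We now finish the proof of Theorem~\ref{th:key}. We first improve the bound on $\tau$.
Since $\int h^2\jb v^2\le C$, Proposition~\ref{pr:tail} gives $\int h^2\le CD^c$
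(by H\"older's inequality when $\gamma+\alpha<0$). As $f\le2\MM+2h^2$, it follows that
\begin{equation}\label{tau}
\tau(\varrho)\le C\,\big(e^{-c\varrho^2}+e^{-c\Lambda}\big).
\end{equation}
In place of \eqref{hell} we use the convexity inequality
\begin{equation}\label{dual}
\Psi(x,y)\ge x\log\frac xy-x+y\ge\xi\,x-e^\xi\,y\qquad(x,y,\xi\ge0).
\end{equation}

Let $j_0$ be a large integer. For $j\ge j_0$ we set
\[
A_j=\{v\ ;\ 2^j\le L(v)<2^{j+1}\},\qquad\varrho_j=\frac{s_0}4\,2^{j/2},\qquad
I_j=\int_{A_j}f\,w\,dv .
\]
The numbers $I_j$ are finite by Proposition~\ref{pr:tail}. We only consider the indices for which
$A_j$ is not empty, so that $2^j\le\Lambda$. On $A_j$ we have $\MM\le e^{-2^j}f$ and
$\jb v\ge2^{j/2}$. Let $\Omega_j$ be the set of the $(v,v_*,\sigma)$ with $v\in A_j$ and
$|v_*|\le R_0$. If $j_0$ is large, then $\varrho_j\ge2R_0$, and $r\ge2\varrho_j/s_0$ on
$\Omega_j$. So \eqref{core} and \eqref{rate} give
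\[
\int_{\Omega_j}B_{\varrho_j}\,ff_*\ge c\,\varrho_j^{-\alpha}\,I_j .
\]
On the other hand,
\[
f'f'_*\le4\,\MM\MM_*+4\,\MM'(h'_*)^2+2\,(h')^2f'_* .
\]
We use $\MM\le e^{-2^j}f$ for the first term. For the other two we use
Lemma~\ref{lem:gain}, Proposition~\ref{pr:tail} and \eqref{tau}. Since $2^j\le\Lambda$, we find
$c_2\in(0,1)$, independent of $j$ and $j_0$, such that
\[
\int_{\Omega_j}B_{\varrho_j}\,f'f'_*\le C\,\varrho_j^{-\alpha}\,e^{-c_22^j}\,(I_j+D).
\]
Then \eqref{dual} with $\xi=c_22^{j-1}$ yields, for $j_0$ large enough,
\begin{align*}
\int_{\Omega_j}B\,\Psi(ff_*,f'f'_*)
&\ge\varrho_j^{-\alpha}\Big[c\,2^jI_j-C\,e^{-c_22^{j-1}}(I_j+D)\Big]\\
&\ge c\,2^{j(1-\alpha/2)}\,I_j-C\,e^{-c_22^{j-1}}D .
\end{align*}
The sets $\Omega_j$ are disjoint, so the sum of the left-hand sides is at most $4D$. Therefore
\[
\int_{L\ge2^{j_0}}f\,w\,L^{1-\alpha/2}\,dv\le C\,D .
\]
On this domain $f\ge\MM$, so that $h^2\le f$. The region $L<2^{j_0}$ is covered by
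Proposition~\ref{pr:tail}. This proves \eqref{key}. \qed

\section{Proof of the lower bounds on the entropy production}\label{sec:low}

\subsection{Large values of the density}

The function $L$ does not see the high peaks of $f$. They are controlled by a separate
and elementary argument.

\begin{lemma}\label{lem:peak}
Assume $\nu>0$ or $\gamma\ge0$. There are constants $K>1$ and $n\ge0$ such that, for all
$f\in\CC$,
\[
\int_Sf\log f\,dv\le C\,D(f),\qquad S=\{v\ ;\ f(v)\ge K\jb v^n\}.
\]
\end{lemma}

\begin{proof}
Let $q=0$ if $\gamma\ge0$, and $q=|\gamma|/\nu$ otherwise. Fix $v$, and put
$t=\frac{s_0}2\jb v^{-q}$. Choose $r_0$ such that a ball of radius $r_0$ has volume
$c_0/2$, and let
\[
Z=\big\{(v_*,\sigma)\ ;\ v_*\in E_f,\ r\ge r_0,\ t\le\sin(\theta/2)\le2t\big\}.
\]
By \eqref{core}, $Z$ has measure $|Z|\asymp t^{N-1}$. On $Z$ we have $r\asymp\jb v$, so
that \eqref{ang} and the choice of $q$ give $B\ge c\,t^{-(N-1)}$.

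For fixed $v$ and $\sigma$, the maps $v_*\mapsto v'$ and $v_*\mapsto v'_*$ are one-to-one on
$\{0<\theta<\pi\}$. Their Jacobians are $2^{-N}(1-\cos\theta)$ and $2^{-N}(1+\cos\theta)$,
which are at least $c\,t^2$ on $Z$. Hence
\[
\int_Z(f'+f'_*)\,dv_*\,d\sigma\le C\,t^{-2}.
\]
By Chebyshev's inequality, there is $Z'\subset Z$ with $|Z'|\ge|Z|/2$ on which
$f'+f'_*\le C\,t^{-N-1}$. In particular $\int_{Z'}B\,dv_*\,d\sigma\ge c$.

Let $n=4q(N+1)$. If $K$ is large and $v\in S$, then $f'f'_*\le C\jb v^{n/2}\le\sqrt f$ and
$ff_*\ge c_0f$ on $Z'$, so that
\[
\Psi(ff_*,f'f'_*)\ge\big(c_0f-\sqrt f\big)\log\big(c_0\sqrt f\big)\ge c\,f\log f .
\]
We integrate against $B$ over $Z'$, and then over $v\in S$.
\end{proof}

\subsection{From the key estimate to the relative entropy}

In this subsection we assume $\nu>0$ or $\gamma\ge0$. Note that \eqref{crit} implies
$\gamma\ge0$. Let $f\in\CC$ with $D=D(f)\le D_0$. If $D=0$, then $f$ is a Maxwellian by
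Proposition~\ref{pr:loc}, and $f=M$. So we suppose $D>0$ and keep the notation of
Section~\ref{sec:key}.

Since $f$ and $M$ have the same mass, momentum and energy,
\[
\int f\log\frac M\MM=\int M\log\frac M\MM\ge\int(M-\MM).
\]
Together with $x\log x-x+1\le C(\sqrt x-1)^2(1+\log_+x)$, this gives
\[
H(f|M)\le\int\Big(f\log\frac f\MM-f+\MM\Big)\le C\int h^2\Big(1+\log_+\frac f\MM\Big).
\]
Let $\ell=\min\{\log_+(f/\MM),\jb v^2\}$, so that $L=\min\{\ell,\Lambda\}$. By
\eqref{Mbounds} and the definition of $S$,
\[
\log_+(f/\MM)\le C\,\ell+{\bf1}_S\log f .
\]
Increasing $K$ if necessary, we have $f\ge\MM$, and so $h^2\le f$, on $S$. Then
Lemma~\ref{lem:peak} yields
\begin{equation}\label{Hl}
H(f|M)\le C\,D+C\int h^2\,(1+\ell)\,dv .
\end{equation}
The function $x\mapsto(1+x)(1+\min\{x,\Lambda\})^{\alpha/2-1}$ is nondecreasing, and
$\ell\le\jb v^2$. Therefore
\[
1+\ell\le2\,P(\jb v)\,w\,(1+L)^{1-\alpha/2},\qquad
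P(x)=\begin{cases}x^{-\gamma}&\mbox{if }1\le x\le\sqrt\Lambda,\\
x^\kappa\,\Lambda^{\alpha/2-1}&\mbox{if }x\ge\sqrt\Lambda .\end{cases}
\]

\smallskip\noindent
{\em The case $\kappa\le0$.} Here $\gamma>0$ and $P\le1$. So \eqref{Hl} and \eqref{key} give
\begin{equation}\label{lin}
H(f|M)\le C\,D .
\end{equation}

\smallskip\noindent
{\em The case $\kappa>0$.} The continuous function $P$ is monotone on $[1,\sqrt\Lambda]$ and
increasing afterwards. So for $R\ge\sqrt\Lambda$, it is bounded on $[1,R]$ by $1+P(R)$.
In \eqref{Hl} we use \eqref{key} for $\jb v\le R$, and $h^2\le f+\MM$ for $\jb v>R$. We obtain
\begin{equation}\label{split}
H(f|M)\le C\,D\,\big(1+R^\kappa\Lambda^{\alpha/2-1}\big)
+C\int_{\jb v>R}(f+\MM)\,\jb v^2\,dv\qquad(R\ge\sqrt\Lambda).
\end{equation}

Let $f\in\CC_m$ with $m=e^{a|v|^\beta}$, $\beta\in(0,2]$. The last integral is at most
$Ce^{-cR^\beta}$, and the choice $R=(C\Lambda)^{1/\beta}$ with $C$ large gives
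\begin{equation}\label{expo}
H(f|M)\le C\,D\,\Lambda^{p_+}.
\end{equation}

Let now $f\in\CC_m$ with $m=\jb v^k$. The last integral in \eqref{split} is at most $CR^{2-k}$.
We define $R$ by $R^{k-2+\kappa}=\Lambda^{1-\alpha/2}/D$. If $D$ is small, then
$R\ge\sqrt\Lambda$ and $R^\kappa\Lambda^{\alpha/2-1}\ge1$. Hence $H(f|M)\le CR^{2-k}$,
that is,
\begin{equation}\label{poly}
D\ge c\,\Lambda^{1-\alpha/2}\,H(f|M)^{1+\frac\kappa{k-2}} .
\end{equation}

\medskip\noindent
{\bf Proof of the sufficiency in Theorem~\ref{th:main}.} Condition \eqref{crit} means that
either $\kappa\le0$, or $\kappa>0$, $\beta>0$ and $p\le0$. When $D\le D_0$, we conclude by
\eqref{lin} or \eqref{expo}. When $D>D_0$, we have $H(f|M)\le(H_0/D_0)\,D$. \qed

\medskip\noindent
{\bf Proof of the lower bounds in Theorem~\ref{th:mod}.} Let $\eta$ be small, and $f\in\CC_m$
with $H(f|M)\ge\eta$. There is nothing to prove if $D\ge\eta$. Otherwise $D$ is small and
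$\Lambda\ge|\log\eta|$, so that \eqref{poly} gives (ii). In case (iii), \eqref{expo} first gives
$\eta\le C\sqrt D$, hence $\Lambda\le C|\log\eta|$. A second use of \eqref{expo} gives
$D\ge c\,\eta\,|\log\eta|^{-p_+}$. \qed

\medskip\noindent
{\bf Proof of the sufficiency in Proposition~\ref{pr:hell}.} If $\gamma+\alpha\ge0$, then
$w\ge1$, and \eqref{key} settles the case $D\le D_0$. For $D>D_0$ it is enough to note that
$\|\sqrt f-\sqrt M\|_{L^2}^2\le2$. \qed

\subsection{Solutions of the Boltzmann equation}

We prove Corollary~\ref{cor}, using two known results on weak solutions satisfying
\eqref{norm}.
\begin{itemize}
\item For hard spheres, Alonso, Ca\~nizo, Gamba and Mouhot \cite{ACGM} proved that there are
$a,C>0$, depending only on $B$, such that
$\int f(t,v)\exp(a\min\{t,1\}|v|)\,dv\le C$ for all $t\ge0$.
\item For the kernels of case (ii) and $\beta\in(0,2]$, Fournier \cite{Fo} proved that
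$\int f(0)\,e^{a|v|^\beta}\le A$ implies $\sup_{t\ge0}\int f(t)\,e^{a'|v|^\beta}\le A'$,
where $a',A'>0$ depend only on $B,\beta,a,A$.
\end{itemize}
In both cases, $f(t)$ stays for $t\ge t_0$ in a fixed class $\CC_m$ for which \eqref{crit}
holds. Theorem~\ref{th:main} gives the first inequality. By \eqref{Hth}, $H(f(t)|M)$ is then
nonincreasing and
\[
\big(1+\lambda(t_2-t_1)\big)\,H(f(t_2)|M)\le H(f(t_1)|M),\qquad t_0\le t_1\le t_2 .
\]
Iterating this bound on finer and finer subdivisions of $[t_0,t]$ gives the second
inequality. \qed

\section{Proof of the optimality}\label{sec:opt}

In this section $B$ is any kernel satisfying {\bf H1-H2}.

\subsection{Maxwellians with a plateau}

Fix $\var>0$; the constants may now depend on it. Let $\eta$ be small and $R$ be large, and
suppose that
\begin{equation}\label{adm}
e_1\ge(1+\var)\,e_0,\qquad\mbox{where}\quad e_0=\log\frac{R^{N+2}}\eta,\quad e_1=\frac{R^2}2 .
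\end{equation}
We write $E=|v|^2/2$, and similarly $E_*,E',E'_*$. We define
\[
F(v)=M(v)\,\exp\phi(E),\qquad\phi(E)=\min\{(E-e_0)_+,\ e_1-e_0\}.
\]
The function $F$ is radial and nonincreasing. It equals $M$ for $E\le e_0$, and
\begin{equation}\label{Fform}
F(v)=(2\pi)^{-N/2}\,\eta\,R^{-N-2}\,e^{-(E-e_1)_+}\qquad\mbox{for }E\ge e_0 .
\end{equation}
In particular, for $q>-N$,
\begin{equation}\label{Fmom}
\int_{E\ge e_0}F\,|v|^q\,dv\le C_q\,\eta\,R^{q-2}.
\end{equation}
Let $\rho=\int F$ and $T=(N\rho)^{-1}\int F|v|^2$. The function $F-M$ is nonnegative and
supported where $|v|^2\ge2e_0\ge N$. So \eqref{Fmom} gives $1\le\rho\le1+C\eta R^{-2}$ and
$1\le T\le1+C\eta$. The density
\[
f_{\eta,R}(v)=\rho^{-1}\,T^{N/2}\,F(\sqrt T\,v)
\]
satisfies \eqref{norm}. For a radial nondecreasing weight $m$, it also satisfies
\begin{equation}\label{fm}
\int f_{\eta,R}\,m\le\int M\,m+\int_{E\ge e_0}F\,m .
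\end{equation}

\begin{lemma}\label{lem:ex}
There are $\eta_0,R_1>0$ such that, if $\eta\le\eta_0$, $R\ge R_1$ and \eqref{adm} holds,
\[
H(f_{\eta,R}|M)\asymp\eta,\qquad D(f_{\eta,R})\le C\,\eta\,R^{-\kappa}\,e_0^{1-\alpha/2}.
\]
\end{lemma}

\begin{proof}
A direct computation gives
\[
H(f_{\eta,R}|M)=\frac1\rho\int F\,\phi(E)\,dv-\log\rho-\frac N2\,(T-1-\log T).
\]
The last two terms are $O(\eta R^{-2}+\eta^2)$. The integral is at most $C\eta$, by
\eqref{Fmom} and $\phi\le e_1$. It is at least $c\eta$, because by \eqref{adm} the shell
$(e_0+e_1)/2\le E\le e_1$ has volume at least $cR^N$, and $\phi\ge cR^2$ there. This proves
the first assertion.

By scaling, $D(f_{\eta,R})=\rho^{-2}T^{-\gamma/2}D(F)$. Let
\[
\Delta=\log\frac{FF_*}{F'F'_*}=\phi(E)+\phi(E_*)-\phi(E')-\phi(E'_*).
\]
Exchanging the primed and unprimed variables, and then the two particles, we get
\[
D(F)=\int_{\Delta>0,\ |v_*|\le|v|}B\,FF_*\,(1-e^{-\Delta})\,\Delta .
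\]
On this domain $\phi(E)>0$, that is, $E>e_0$. We bound $\Delta$ in two ways. Since $\phi$ is
$1$-Lipschitz and $E'-E=E_*-E'_*$,
\[
\Delta\le2\,|E'_*-E_*|\le2\,\delta\,(|v_*|+\delta).
\]
Next, $\min\{x,e_1\}-e_0\le\phi(x)\le\min\{x,e_1\}$, so that
\[
\phi(E')+\phi(E'_*)\ge\min\{E+E_*,e_1\}-2e_0\ge\phi(E)-2e_0,
\]
and $\Delta\le2e_0+E_*$. Considering separately $\delta\le1$ and $\delta\ge1$, we deduce
\[
(1-e^{-\Delta})\,\Delta\le\min\{\Delta,\Delta^2\}\le C\,\jb{v_*}^2\,\min\{\delta^2,e_0\}.
\]
By {\bf H2}, $\int_{\Sp}b\,\min\{\delta^2,e_0\}\,d\sigma\le C\,r^\alpha e_0^{1-\alpha/2}$ for
all $r>0$. Hence
\[
D(F)\le C\,e_0^{1-\alpha/2}\int_{E\ge e_0}F(v)\,
\Big(\int_{|v_*|\le|v|}F_*\,\jb{v_*}^2\,r^{\gamma+\alpha}\,dv_*\Big)\,dv .
\]
The inner integral is at most $C|v|^{\gamma+\alpha}$. For $r\ge|v|/2$, this follows from
$r\asymp|v|$ and the bound on the energy of $F$. For $r\le|v|/2$, it follows from
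$\gamma+\alpha>-N$ and from $F_*\le C|v_*|^{-N-2}$, which holds since $F$ is radial and
nonincreasing with bounded energy. We conclude by \eqref{Fmom} with $q=\gamma+\alpha$.
\end{proof}

\subsection{Choice of the parameters}

We decrease $\eta_0$ so that the densities of Lemma~\ref{lem:ex} belong to $\CC$.

\medskip\noindent
{\bf Proof of the upper bounds in Theorem~\ref{th:mod}.} We only use $\kappa>0$. The
expressions in (ii) and (iii) change by a bounded factor when $\eta$ is multiplied by a
constant. So it is enough to produce elements of $\CC_m$ with $H\asymp\eta$ and the
required bound on $D$.

(i) We fix $\eta\le\eta_0$ and let $R\to\infty$. Then \eqref{adm} holds with $\var=1$, and
$D(f_{\eta,R})=O(R^{-\kappa}\log R)\to0$.

(ii) We take $R=(c_3/\eta)^{1/(k-2)}$. By \eqref{Fmom} and \eqref{fm}, $f_{\eta,R}\in\CC_m$ if
$c_3$ is a small constant. For small $\eta$, \eqref{adm} holds with $\var=1$, and
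$e_0\asymp|\log\eta|$. Lemma~\ref{lem:ex} gives the result.

(iii) We define $R$ by $aR^\beta=|\log\eta|$. Then $e_0\sim|\log\eta|$ as $\eta\to0$. Recall
that either $\beta<2$, or $\beta=2$ and $a<1/2$. In both cases, for some fixed $\var>0$ and
all small $\eta$, \eqref{adm} holds and $a\beta R^{\beta-2}\le1-\var$. By concavity,
\[
a|v|^\beta\le aR^\beta+(1-\var)\,(E-e_1)_+ .
\]
So \eqref{Fform} gives $\int_{E\ge e_0}Fm\le C\eta R^{-2}e^{aR^\beta}=CR^{-2}$, and
$f_{\eta,R}\in\CC_m$ for small $\eta$. Lemma~\ref{lem:ex} yields
\begin{equation}\label{upexp}
H(f_{\eta,R}|M)\asymp\eta,\qquad D(f_{\eta,R})\le C\,\eta\,|\log\eta|^{-p},
\end{equation}
which is the required bound when $p\ge0$.

When $p<0$ we take instead $f=M(1+\sqrt\eta\,\psi)$, where $\psi\in C_c^\infty$ is nonzero and
orthogonal to $1,v,|v|^2$ in $L^2(M\,dv)$. For small $\eta$ we have $f\in\CC_m$ and
$H(f|M)\asymp\eta$, while $D(f)\le C\eta\int B\,MM_*\,\delta^2\le C\eta$. \qed

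\medskip\noindent
{\bf Proof of the necessity in Theorem~\ref{th:main}.} If \eqref{crit} fails, then $\kappa>0$.
For $\beta=0$, the densities of case (i) above contradict \eqref{CC}. For $\beta>0$ we have
$p>0$, and \eqref{upexp} contradicts \eqref{CC}. \qed

\medskip\noindent
{\bf Proof of the necessity in Proposition~\ref{pr:hell}.} Let $\gamma+\alpha<0$. We fix
$\eta\le\eta_0$ and let $R\to\infty$. By Lemma~\ref{lem:ex}, $D(f_{\eta,R})=o(R^{-2})$. If the
inequality were true, then after rescaling there would be Maxwellians $\MM_R$ with
\[
\big\|\sqrt F-\sqrt{\MM_R}\big\|_{L^2}^2=o(R^{-2}).
\]
Since $F\to M$ in $L^1$, also $\MM_R\to M$ in $L^1$, and the parameters of $\MM_R$ converge to
those of $M$. The mass of $\MM_R$ in the shell $R/2\le|v|\le R$ is then exponentially small.
By \eqref{Fform}, the mass of $F$ in this shell is at least $c\eta R^{-2}$, which is a
contradiction. \qed

\begin{thebibliography}{99}

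\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg,
Entropy dissipation and long-range interactions,
{\em Arch. Ration. Mech. Anal.} 152 (2000).

\bibitem{AMUXY} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu, T. Yang,
The Boltzmann equation without angular cutoff in the whole space: I, Global existence
for soft potential, {\em J. Funct. Anal.} 262 (2012).

\bibitem{ACGM} R. Alonso, J. A. Ca\~nizo, I. Gamba, C. Mouhot,
A new approach to the creation and propagation of exponential moments in the Boltzmann
equation, {\em Comm. Partial Differential Equations} 38 (2013).

\bibitem{BC} A. V. Bobylev, C. Cercignani,
On the rate of entropy production for the Boltzmann equation,
{\em J. Stat. Phys.} 94 (1999).

\bibitem{BD} M. Breden, L. Desvillettes,
Rigorous study of the equilibria of collision kernels appearing in the theory of weak
turbulence, {\em Arch. Ration. Mech. Anal.}

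\bibitem{CC} E. A. Carlen, M. C. Carvalho,
Strict entropy production bounds and stability of the rate of convergence to equilibrium
for the Boltzmann equation, {\em J. Stat. Phys.} 67 (1992).

\bibitem{Ce} C. Cercignani,
$H$-theorem and trend to equilibrium in the kinetic theory of gases,
{\em Arch. Mech.} 34 (1982).

\bibitem{D89} L. Desvillettes,
Entropy dissipation rate and convergence in kinetic equations,
{\em Comm. Math. Phys.} 123 (1989).

\bibitem{D15} L. Desvillettes,
Entropy dissipation estimates for the Landau equation in the Coulomb case and
applications, {\em J. Funct. Anal.} 269 (2015).

\bibitem{DM} L. Desvillettes, C. Mouhot,
Stability and uniqueness for the spatially homogeneous Boltzmann equation with long-range
interactions, {\em Arch. Ration. Mech. Anal.} 193 (2009).

\bibitem{DMV} L. Desvillettes, C. Mouhot, C. Villani,
Celebrating Cercignani's conjecture for the Boltzmann equation,
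{\em Kinet. Relat. Models} 4 (2011).

\bibitem{DV} L. Desvillettes, C. Villani,
On the spatially homogeneous Landau equation for hard potentials. II. $H$-theorem and
applications, {\em Comm. Partial Differential Equations} 25 (2000).

\bibitem{Fo} N. Fournier,
On exponential moments of the homogeneous Boltzmann equation for hard potentials without
cutoff, {\em Comm. Math. Phys.} 387 (2021).

\bibitem{FG} N. Fournier, H. Gu\'erin,
On the uniqueness for the spatially homogeneous Boltzmann equation with a strong angular
singularity, {\em J. Stat. Phys.} 131 (2008).

\bibitem{FM} N. Fournier, C. Mouhot,
On the well-posedness of the spatially homogeneous Boltzmann equation with a moderate
angular singularity, {\em Comm. Math. Phys.} 289 (2009).

\bibitem{GS} P. T. Gressman, R. M. Strain,
Global classical solutions of the Boltzmann equation without angular cut-off,
{\em J. Amer. Math. Soc.} 24 (2011).

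\bibitem{ISV} C. Imbert, L. Silvestre, C. Villani,
On the monotonicity of the Fisher information for the Boltzmann equation,
arXiv:2409.01183.

\bibitem{Lu} X. Lu,
Conservation of energy, entropy identity, and local stability for the spatially homogeneous
Boltzmann equation, {\em J. Stat. Phys.} 96 (1999).

\bibitem{Mo} C. Mouhot,
Rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with
hard potentials, {\em Comm. Math. Phys.} 261 (2006).

\bibitem{MS} C. Mouhot, R. M. Strain,
Spectral gap and coercivity estimates for linearized Boltzmann collision operators without
angular cutoff, {\em J. Math. Pures Appl.} 87 (2007).

\bibitem{TV} G. Toscani, C. Villani,
Sharp entropy dissipation bounds and explicit rate of trend to equilibrium for the spatially
homogeneous Boltzmann equation, {\em Comm. Math. Phys.} 203 (1999).

\bibitem{Vi} C. Villani,
Cercignani's conjecture is sometimes true and always almost true,
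{\em Comm. Math. Phys.} 234 (2003).

\bibitem{We} B. Wennberg,
Entropy dissipation and moment production for the Boltzmann equation,
{\em J. Stat. Phys.} 86 (1997).

\end{thebibliography}

\end{document}
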